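\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\bA}{{\mathbf A}}
\newcommand{\bB}{{\mathbf B}}
\newcommand{\bH}{{\mathbf H}}
\newcommand{\bL}{{\mathbf L}}
\newcommand{\bM}{{\mathbf M}}
\newcommand{\bQ}{{\mathbf Q}}
\newcommand{\bU}{{\mathbf U}}
\newcommand{\bV}{{\mathbf V}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\ri}{{\rm i}}
\newcommand{\lal}{\langle}
\newcommand{\ral}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Img}{Im}
\DeclareMathOperator{\Real}{Re}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
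\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Accretive Intertwiners and the Spectral Shift Function]
{Accretive Intertwiners and the Splitting of the Spectral Shift Function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Albeverio, Makarov, and Motovilov
on the spectral shift function of a self-adjoint block operator matrix
$\bH=\bA+\bB$, where $\bA=A_0\oplus A_1$ and $\bB$ is bounded and
off-diagonal. The theorem provides reducing graph subspaces with angular
operators $Q_{ji}$, splits $\xi(\lambda;\bH,\bA)$ into the two terms
$\xi(\lambda;A_i+B_{ij}Q_{ji},A_i)$, $j=1-i$, and asserts that the $i$th
term vanishes on $\spec(A_j)$. We obtain the angular operators in the closed
form $Q_{ji}=-T_{jj}^{-1}T_{ji}$, where $T$ is an explicit operator with
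strictly positive real part. The splitting follows from the triangular
factorization of a $2\times2$ matrix, and the vanishing from a second use
of the construction of $T$. The two smallness assumptions of the original
theorem are replaced by the weaker condition
$\|\bB\|<\frac12\dist\{\spec(A_0),\spec(A_1)\}$. Under this condition the
construction applies to all bounded self-adjoint perturbations, so it also
gives the optimal constant $1/2$ in the subspace perturbation problem.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Coupling two self-adjoint operators turns their invariant subspaces and
moves their spectra. For block operator matrices the first effect is
described by a Riccati equation and the second by the Lifshits--Krein
spectral shift function (see \cite{AL95}, \cite{AL00}, \cite{ALMS},
\cite{AMM}, \cite{Ya}).

The object of this paper is the matrix
\begin{equation}\label{H}
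\bH=\bA+\bB,\qquad
\bA=\begin{pmatrix}A_0&0\\0&A_1\end{pmatrix},\qquad
\bB=\begin{pmatrix}0&B_{01}\\B_{10}&0\end{pmatrix},
\end{equation}
in a separable Hilbert space $\cH=\cH_0\oplus\cH_1$. Here $A_0,A_1$ are
self-adjoint, possibly unbounded, and $B_{10}=B_{01}^*$ is bounded.
Throughout, $i\in\{0,1\}$ and $j=1-i$.

A bounded operator
\begin{equation}\label{Q}
\bQ=\begin{pmatrix}0&Q_{01}\\Q_{10}&0\end{pmatrix},\qquad Q_{01}=-Q_{10}^*,
\end{equation}
determines the mutually orthogonal graph subspaces
$\cG_i=\{x+Q_{ji}x:\,x\in\cH_i\}$. They reduce $\bH$ exactly when $\bQ$ is a
\emph{strong solution} of the Riccati equation
\begin{equation}\label{Ric}
\bQ\bA-\bA\bQ+\bQ\bB\bQ=\bB,
\end{equation}
that is, when $\bQ$ maps $\dom(\bA)$ into itself and \eqref{Ric} holds
there. In that case $\bH$ is similar to $L_0\oplus L_1$, where
$L_i=A_i+B_{ij}Q_{ji}$.

The main theorem of Albeverio, Makarov, and Motovilov
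\cite[Theorem 7.13]{AMM} makes three assertions. First, \eqref{Ric} has a
strong solution \eqref{Q} if the spectra of $A_0$ and $A_1$ are at distance
$d>0$ and either $\bB$ is small, in one of two senses, or $\spec(A_0)$ lies
below $\spec(A_1)$. Second, if in addition $\bB$ is Hilbert--Schmidt and the
resolvents of $\bH$ and $\bA$ differ by a trace class operator, then the
spectral shift functions of the pairs $(L_i,A_i)$ are defined and
\begin{equation}\label{split}
\xi(\lambda;\bH,\bA)=\xi(\lambda;L_0,A_0)+\xi(\lambda;L_1,A_1)\pmod\bbZ
\quad\text{for a.\,e. }\lambda\in\bbR.
\end{equation}
Third, the summands can then be chosen so that
\begin{equation}\label{vanish}
\xi(\lambda;L_i,A_i)=0\quad\text{for a.\,e. }\lambda\in\spec(A_j).
\end{equation}
A conditional version, \cite[Theorem 6.1]{AMM}, gives \eqref{split} without
spectral separation, starting from a suitable Hilbert--Schmidt solution
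$\bQ$. For subordinated spectra and trace class $\bB$ the splitting is due
to Adamjan and Langer \cite{AL00}.

The proof in \cite{AMM} has three separate existence arguments: a fixed
point argument built on operator Stieltjes integrals, another built on the
sharp constant $\pi/2$ for the Sylvester equation, and an appeal to
\cite{ALMS}. The splitting rests on a commutator theorem of Lauric and
Pearcy. The vanishing is obtained by following the angular operators and the
spectral shift functions along the path $\bA+t\bB$. Later work clarified the
domain questions \cite{MSS} and extended the existence statement to
$\|\bB\|<0.694\,d$ (see \cite{KMM07}, \cite{Se16}). These extensions again
depend on the constant $\pi/2$, together with refined spectral enclosures.
We know of no later proof of \eqref{split} and \eqref{vanish}.

Our aim is to prove both theorems of \cite{AMM} without these tools. Apart
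from the spectral theorem and the basic properties of traces, determinants,
and Poisson integrals, we use only Krein's theorem on the existence of the
spectral shift function. The main new point is that for $\|\bB\|<1$ the
operator
\[
T=\frac2\pi\int_\bbR\frac{\sin t-t\cos t}{t^3}\,
e^{-\ri t\bA}e^{\ri t\bH}\,dt
\]
has strictly positive real part. This takes one integration by parts. If
$d\ge2$, which is a matter of scaling when $\|\bB\|<d/2$, then
$Q_{ji}=-T_{jj}^{-1}T_{ji}$ solves the Riccati equation.

The material is arranged in five further sections.

Section \ref{SecT} studies the operator $T$. Off-diagonality plays no role
there, and as a by-product we answer a question of Kostrykin, Makarov, and
Motovilov \cite{KMM03} (Remark \ref{spp}).

Section \ref{SecSSF} recalls the spectral shift function and its
normalization, and Section \ref{SecGraph} the block diagonalization of $\bH$.

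Section \ref{SecSplit} proves the conditional splitting theorem
(Theorem \ref{ThSplit}).

Section \ref{SecMain} treats separated spectra and ends with the main result
(Theorem \ref{main}).

\section{Accretive intertwiners}\label{SecT}

We write $\cB_1$ and $\cB_2$ for the trace and Hilbert--Schmidt classes,
$\|\cdot\|_2$ for the Hilbert--Schmidt norm, and $E_S(\cdot)$ for the
spectral measure of a self-adjoint operator $S$. Inner products are linear
in the first argument. Operator integrals are taken in the weak sense.

\begin{definition}
Let $P_i$ and $E_i$ be orthogonal projections with $P_0+P_1=E_0+E_1=I$. An
\emph{accretive intertwiner} for these projections is a bounded operator $T$
such that $P_iT=TE_i$, $i=0,1$, and $\Real T\ge cI$ for some $c>0$.
\end{definition}

\begin{lemma}\label{graph}
Let $T$ be an accretive intertwiner, and let $T_{kl}$ be its blocks with
respect to $\ran P_0\oplus\ran P_1$.
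\begin{enumerate}
\item[(i)] The subspace $\ran E_i$ is the graph of
$Q_{ji}=-T_{jj}^{-1}T_{ji}$, and $Q_{01}=-Q_{10}^*$.
\item[(ii)] If $T-I\in\cB_2$, then $Q_{ji}\in\cB_2$. If also
$E_0-P_0\in\cB_1$, then $\tr(E_0-P_0)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Both $T$ and $T_{jj}$ have real part at least $c$, so they are boundedly
invertible. Hence
\[
\ran E_i=\ker(TE_j)=\ker(P_jT)=\{x_i+x_j:\ T_{ji}x_i+T_{jj}x_j=0\}.
\]
The orthogonality of the two graphs means that $Q_{01}=-Q_{10}^*$.

(ii) Since $T_{ji}$ is a block of $T-I$, we have $Q_{ji}\in\cB_2$. Put
$q=Q_{10}$ and $Gx=x+qx$ for $x\in\ran P_0$. Then $E_0=G(G^*G)^{-1}G^*$, so
the diagonal blocks of $E_0-P_0$ are $-(I+q^*q)^{-1}q^*q$ and
$q(I+q^*q)^{-1}q^*$. Their traces cancel.
\end{proof}

Consider the even integrable function
\[
k(t)=\frac1{2\pi}\int_{-1}^1(1-s^2)e^{-\ri st}\,ds
=\frac2\pi\,\frac{\sin t-t\cos t}{t^3}.
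\]
By Fourier inversion,
\begin{equation}\label{khat}
\int_\bbR k(t)\,dt=1,\qquad
\int_\bbR k(t)e^{\ri st}\,dt=0\quad\text{for }|s|\ge1.
\end{equation}

\begin{theorem}\label{key}
Let $A$ and $B$ be self-adjoint operators in $\cH$ with $b=\|B\|<1$. Put
\[
H=A+B,\qquad W(t)=e^{-\ri tA}e^{\ri tH},\qquad T=\int_\bbR k(t)W(t)\,dt.
\]
Then:
\begin{enumerate}
\item[(i)] $\Real T\ge\frac12(1-b^2)I$;
\item[(ii)] $E_A(\sigma)TE_H(\Sigma)=0$ for Borel sets with
$\dist\{\sigma,\Sigma\}\ge1$;
\item[(iii)] $T-I\in\cB_2$ if $B\in\cB_2$.
\end{enumerate}
\end{theorem}

\begin{proof}
The function $W$ has the strongly continuous strong derivative
$W'(t)=\ri e^{-\ri tA}Be^{\ri tH}$. This is clear on $\dom(A)=\dom(H)$, and
the integrated identity extends to $\cH$ by continuity.

(i) Let $\|x\|=1$ and $f(t)=\Real\lal W(t)x,x\ral$. Since $B$ is
self-adjoint,
\begin{equation}\label{point}
\begin{split}
f(t)\cos t-f'(t)\sin t
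&=\Real\lal(\cos t-\ri B\sin t)e^{\ri tH}x,e^{\ri tA}x\ral\\
&\le(\cos^2t+b^2\sin^2t)^{1/2}\le1-\tfrac12(1-b^2)\sin^2t.
\end{split}
\end{equation}
Set $F(t)=(f(t)\sin t-t)/t^2$ for $t\ne0$. Differentiating and using
\eqref{point}, we get
\begin{equation}\label{parts}
\pi k(t)f(t)+F'(t)=\frac{1-f(t)\cos t+f'(t)\sin t}{t^2}
\ge\frac{1-b^2}2\,\frac{\sin^2t}{t^2}.
\end{equation}
The function $F$ tends to $0$ at $\pm\infty$. Since $f(0)=1$, it has the
same limit $f'(0)$ on both sides of $0$. So the integral of $F'$ over
$\varepsilon<|t|<1/\varepsilon$ tends to zero as $\varepsilon\downarrow0$.
As $\int_\bbR t^{-2}\sin^2t\,dt=\pi$, integration of \eqref{parts} gives
\[
\Real\lal Tx,x\ral=\int_\bbR k(t)f(t)\,dt\ge\tfrac12(1-b^2).
\]

(ii) Let $x\in\ran E_H(\Sigma)$, $y\in\ran E_A(\sigma)$, and let $\{e_n\}$
be an orthonormal basis. By Parseval's identity,
\[
\lal W(t)x,y\ral=\sum_n\int_\Sigma\int_\sigma e^{\ri t(\lambda-\mu)}\,
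\lal e_n,E_A(d\mu)y\ral\,\lal E_H(d\lambda)x,e_n\ral,
\]
and the partial sums are bounded by $\|x\|\,\|y\|$. We may therefore
integrate against $k$ term by term. Each term gives zero, by Fubini's theorem
and \eqref{khat}.

(iii) For $t>0$ put
\[
m(t)=\int_t^\infty k(s)\,ds
=\frac2\pi\Bigl(\frac{\sin t}{t^2}-\int_t^\infty\frac{\sin s}{s^3}\,ds\Bigr).
\]
This function is bounded and is $O(t^{-2})$ at infinity, hence integrable.
Integrating by parts,
\[
T-I=\int_0^\infty k(t)\bigl(W(t)+W(-t)-2I\bigr)dt
=\int_0^\infty m(t)\bigl(W'(t)-W'(-t)\bigr)dt.
\]
Thus $\|T-I\|_2\le2\|m\|_{L^1}\|B\|_2$.
\end{proof}

\begin{corollary}\label{half}
Let $A$ and $B$ be self-adjoint, $B$ bounded, and $H=A+B$. Suppose that
$\spec(A)$ is the union of nonempty sets $\sigma_0,\sigma_1$ with
\[
d=\dist\{\sigma_0,\sigma_1\}>2\|B\|,
\]
and let $\Sigma_i$ be the closed $\|B\|$-neighborhood of $\sigma_i$. Then
$\spec(H)\subset\Sigma_0\cup\Sigma_1$, and the projections
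$P_i=E_A(\sigma_i)$, $E_i=E_H(\Sigma_i)$ have an accretive intertwiner $T$,
with $T-I\in\cB_2$ if $B\in\cB_2$.
\end{corollary}

\begin{proof}
The inclusion follows from the Neumann series. Multiplying $A$ and $B$ by
$2/d$, we may assume that $d=2$ and $\|B\|<1$. Then
$\dist\{\sigma_i,\Sigma_j\}>1$, so the operator $T$ of Theorem \ref{key}
satisfies $P_0TE_1=P_1TE_0=0$. Hence $P_iT=P_iTE_i=TE_i$.
\end{proof}

\begin{remark}\label{spp}
By Lemma \ref{graph}, the subspace $\ran E_0$ in Corollary \ref{half} is the
graph of a bounded operator on $\ran P_0$. Equivalently,
\[
\|E_{A+B}(\Sigma_0)-E_A(\sigma_0)\|<1\quad\text{whenever}\quad\|B\|<d/2.
\]
Whether this holds is the subspace perturbation problem of \cite{KMM03}. The
best earlier result known to us requires $\|B\|<0.4548\ldots d$
\cite{Se18}. The constant $1/2$ is the largest for which the spectral gaps
must stay open.
\end{remark}

\begin{remark}
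Fourier integrals of two unitary groups were used in subspace perturbation
theory by Bhatia, Davis, and McIntosh \cite{BDM}, who bound the norm of such
an integral by the $L^1$-norm of its kernel. Theorem \ref{key} bounds the
real part from below instead. The function $k$ is a Bochner--Riesz kernel,
and the combination of $f$ and $f'$ in \eqref{point} is the one familiar from
the Bernstein--Szeg\H{o} inequality. The trace identity in Lemma
\ref{graph}\,(ii) is a special case of the index formula for a pair of
projections \cite{ASS}.
\end{remark}

\section{The spectral shift function and its normalization}\label{SecSSF}

Closed operators $S,S'$ with real spectra are called \emph{resolvent
comparable} if $(S-z)^{-1}-(S'-z)^{-1}\in\cB_1$ for one, and hence for every,
non-real $z$. For such a pair and $\Img z>0$ put
\[
C_z(S)=(S-\bar z)(S-z)^{-1}=I+(z-\bar z)(S-z)^{-1},
\]
\[
\Delta_z(S,S')=\det\bigl(C_z(S)C_z(S')^{-1}\bigr).
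\]
The determinant $\Delta_z$ is multiplicative over orthogonal sums, and
\begin{equation}\label{chain}
\Delta_z(S,S'')=\Delta_z(S,S')\,\Delta_z(S',S'').
\end{equation}

\begin{theorem}[Krein \cite{Kr}; see {\cite[Section 8.7]{Ya}}]\label{Krein}
For resolvent comparable self-adjoint operators $S,S'$ there is a real
function $\xi=\xi(\cdot\,;S,S')$ in $L^1(\bbR;(1+\lambda^2)^{-1}d\lambda)$
with the following properties. If $\varphi\in C_0^\infty(\bbR)$, or
$\varphi(\lambda)=(\lambda-z)^{-1}$ with $z\notin\bbR$, then
$\varphi(S)-\varphi(S')\in\cB_1$ and
\begin{equation}\label{trace}
\tr\bigl(\varphi(S)-\varphi(S')\bigr)
=\int_\bbR\varphi'(\lambda)\xi(\lambda)\,d\lambda.
\end{equation}
Moreover,
\begin{equation}\label{norm}
\Delta_z(S,S')=\exp\Bigl(-2\ri\int_\bbR
\frac{\Img z}{|\lambda-z|^2}\,\xi(\lambda)\,d\lambda\Bigr),\qquad\Img z>0.
\end{equation}
\end{theorem}

Formula \eqref{trace} fixes $\xi$ up to a real constant, and \eqref{norm} is
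the customary normalization of that constant through Cayley transforms. We
record two standard consequences.

\begin{lemma}\label{integer}
\begin{enumerate}
\item[(i)] Formula \eqref{norm} determines $\xi$ almost everywhere up to one
additive integer.
\item[(ii)] On an open interval that misses $\spec(S)\cup\spec(S')$, the
function $\xi$ is almost everywhere equal to an integer constant.
\end{enumerate}
\end{lemma}

\begin{proof}
The exponent in \eqref{norm} is $-2\pi\ri$ times the Poisson integral of
$\xi$. The Poisson integral of the difference of two solutions is therefore
continuous and integer-valued, hence constant. This proves (i). In (ii),
$\xi$ is constant on the interval by \eqref{trace}. The constant is an
integer because $\Delta_{\lambda+\ri\varepsilon}(S,S')\to1$ as
$\varepsilon\downarrow0$ for $\lambda$ in the interval.
\end{proof}

\begin{definition}[{\cite[Section 4]{AMM}}]\label{adm}
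Let $\cA$ consist of the bounded operators $V$ such that every trace class
commutator $VR-RV$ with bounded $R$ has trace zero. An operator $L$ is
\emph{admissible} if $L=V^{-1}\widehat LV$, where $V\in\cA$ is boundedly
invertible and $\widehat L$ is self-adjoint and resolvent comparable with
$L$. One calls $\widehat L$ a \emph{self-adjoint representative} of $L$. For
resolvent comparable admissible operators $L,K$ one sets
$\xi(\cdot\,;L,K)=\xi(\cdot\,;\widehat L,\widehat K)$.
\end{definition}

Cyclicity of the trace gives $I+\cB_1\subset\cA$. Our proofs of
admissibility use no other elements of $\cA$.

\begin{remark}\label{rep}
The choice of representatives affects $\xi(\cdot\,;L,K)$ only through an
additive constant. Indeed, taking $R=V^{-1}(\widehat L-z)^{-1}$ shows that
$\tr\bigl((\widehat L-z)^{-1}-(L-z)^{-1}\bigr)=0$ for all non-real $z$. By
\eqref{trace}, the spectral shift function of two representatives of $L$ is
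then constant, and \eqref{chain} gives the claim. If $\spec(L)\ne\bbR$, this
constant is an integer by Lemma \ref{integer}\,(ii). This is the situation in
Theorem \ref{main}.

If $\spec(L)=\bbR$, an identity modulo $\bbZ$ must specify the
representative, a point not made in \cite[Corollary 4.6]{AMM}. For example,
let $L$ be the self-adjoint operator for which $X=C_\ri(L)$ is the right
shift in $\ell^2(\bbZ)$, let $P$ project onto $\ell^2(\bbZ_+)$, and let
$V=e^{\ri\alpha P}$, $\alpha\in\bbR$. Commutators with $V$ are off-diagonal
with respect to $P$, so $V\in\cA$. Yet
$\Delta_\ri(VLV^{-1},L)=\det e^{\ri\alpha(P-XPX^{-1})}=e^{\ri\alpha}$. In
Theorem \ref{ThSplit} we therefore name the representatives. They are the
ones used in the proof of \cite[Theorem 6.1]{AMM}.
\end{remark}

\section{Reducing graph subspaces and the Riccati equation}\label{SecGraph}

The facts in this section are known (see \cite[Section 5]{AMM} and
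\cite{MSS}), and we prove them for completeness. The use of a common regular
point to control the domains comes from \cite{MSS}.

\begin{hypothesis}\label{block}
The spaces $\cH_0,\cH_1$ are nonzero and separable, and $P_i$ is the
orthogonal projection of $\cH=\cH_0\oplus\cH_1$ onto $\cH_i$. The operator
$\bH$ is given on $\dom(\bA)$ by \eqref{H}, with $A_i$ self-adjoint and
$B_{10}=B_{01}^*$ bounded.
\end{hypothesis}

Given $\bQ$ as in \eqref{Q}, put
\[
\bV=I+\bQ,\qquad\bL=\bA+\bB\bQ=L_0\oplus L_1.
\]
Since $\bQ^*=-\bQ$, the operator $\bV$ is boundedly invertible. It maps
$\cH_i$ onto $\cG_i$, so $E_i=\bV P_i\bV^{-1}$ is the orthogonal projection
onto $\cG_i$.

\begin{lemma}\label{diag}
Under Hypothesis \ref{block} the following are equivalent:
\begin{enumerate}
\item[(i)] the subspaces $\cG_0,\cG_1$ reduce $\bH$;
\item[(ii)] $\bQ$ is a strong solution of \eqref{Ric};
\item[(iii)] $\bV^{-1}\bH\bV=\bL$, including equality of domains.
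\end{enumerate}
\end{lemma}

\begin{proof}
Any $z$ with large imaginary part is a regular point of both $\bH$ and $\bL$.
Each of the inclusions
\begin{equation}\label{incl}
\bV\bL\subset\bH\bV,\qquad\bV^{-1}\bH\subset\bL\bV^{-1}
\end{equation}
implies $(\bH-z)^{-1}\bV=\bV(\bL-z)^{-1}$ and is thus equivalent to (iii).
The first inclusion, multiplied out, is (ii). Also, (iii) implies (i),
because $P_i$ commutes with $\bL$.

Assume (i). We have $P_iE_i=P_i\bV^{-1}$ and $P_jE_i=\bQ P_iE_i$. Hence
$\bV^{-1}=\sum_iP_iE_i$ maps $\dom(\bA)$ into itself, and for
$x\in\dom(\bA)$
\[
\bV^{-1}\bH x=\sum_iP_i\bH E_ix=\sum_i(\bA P_iE_i+\bB P_jE_i)x=\bL\bV^{-1}x.
\]
This is the second inclusion in \eqref{incl}.
\end{proof}

Suppose that these conditions hold. In the polar decomposition $\bV=\bU\bM$
the factor $\bM=(I-\bQ^2)^{1/2}=M_0\oplus M_1$ is block diagonal. Therefore
\begin{equation}\label{Hi}
\widehat\bH:=\bU^*\bH\bU=\bM\bL\bM^{-1}=H_0\oplus H_1,\qquad
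H_i=M_iL_iM_i^{-1}.
\end{equation}
As $\bU\cH_i=\cG_i$, the operator $H_i$ is self-adjoint and unitarily
equivalent to the part of $\bH$ in $\cG_i$.

\section{Triangular factorization and the splitting formula}\label{SecSplit}

The next statement is \cite[Theorem 6.1]{AMM}. The homomorphism $\chi$ in
its proof is the determinant of a multiplicative commutator, an invariant
that goes back to Helton and Howe \cite{HH} and Brown \cite{Br}.

\begin{theorem}\label{ThSplit}
Assume Hypothesis \ref{block}, and let $\bQ$ of the form \eqref{Q} satisfy
the equivalent conditions of Lemma \ref{diag}. Suppose that
\begin{enumerate}
\item[(i)] $\bQ\in\cB_2$;
\item[(ii)] $\bB\bQ(\bA-z)^{-1}\in\cB_1$ for some non-real $z$;
\item[(iii)] the pair $(\bH,\bA)$ is resolvent comparable.
\end{enumerate}
Then $L_i$ is admissible, has $H_i$ as a self-adjoint representative, and is
resolvent comparable with $A_i$. Furthermore,
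\begin{equation}\label{splitH}
\xi(\lambda;\bH,\bA)=\xi(\lambda;H_0,A_0)+\xi(\lambda;H_1,A_1)\pmod\bbZ
\quad\text{for a.\,e. }\lambda\in\bbR.
\end{equation}
In other words, \eqref{split} holds with the representatives $H_i$ and $A_i$.
\end{theorem}

\begin{proof}
By (i), $\bM-I=-\bQ^2(\bM+I)^{-1}\in\cB_1$. Hence $M_i\in\cA$, and
$L_i=M_i^{-1}H_iM_i$ is resolvent comparable with $H_i$. By (ii),
\[
(\bL-z)^{-1}-(\bA-z)^{-1}=-(\bL-z)^{-1}\bB\bQ(\bA-z)^{-1}\in\cB_1.
\]
This proves the assertions about $L_i$. Together with (iii), it shows that
$\bA$, $\bH$, $\bL$, and $\widehat\bH$ are mutually resolvent comparable.

Now take any $z$ with $\Img z>0$ and let $X=C_z(\bL)$, an invertible block
diagonal operator. The boundedly invertible $S$ with $SX-XS\in\cB_1$ form a
group $\Gamma$. For $S\in\Gamma$ put
\[
[S]=SXS^{-1}X^{-1},\qquad\chi(S)=\det[S].
\]
Since $[SS']=S[S']S^{-1}[S]$, the map $\chi$ is multiplicative. It equals $1$
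in the following two cases.
\begin{enumerate}
\item[(a)] If $S-I\in\cB_1$, then $\chi(S)=\det S\,\det(XS^{-1}X^{-1})=1$.
\item[(b)] If $S\in\Gamma$ is block triangular with identity diagonal, then
so is $[S]$. Thus $[S]-I$ is nilpotent and $\chi(S)=1$.
\end{enumerate}

We have $\bV\in\Gamma$, because $\bV X\bV^{-1}=C_z(\bH)$ differs from $X$ by
a trace class operator. So both off-diagonal blocks of $\bQ X-X\bQ$ are trace
class. Consequently the outer factors in
\[
\bV=\begin{pmatrix}I&0\\Q_{10}&I\end{pmatrix}
\begin{pmatrix}I&0\\0&I+Q_{10}Q_{10}^*\end{pmatrix}
\begin{pmatrix}I&Q_{01}\\0&I\end{pmatrix}
\]
belong to $\Gamma$ and are of type (b). The middle factor and $\bM$ are of
type (a). Therefore
\[
\Delta_z(\bH,\bL)=\chi(\bV)=1,\qquad\Delta_z(\widehat\bH,\bL)=\chi(\bM)=1.
\]
By \eqref{chain},
\[
\Delta_z(\bH,\bA)=\Delta_z(\bL,\bA)=\Delta_z(\widehat\bH,\bA)
=\Delta_z(H_0,A_0)\,\Delta_z(H_1,A_1),
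\]
and Lemma \ref{integer}\,(i) yields \eqref{splitH}.
\end{proof}

\section{The case of separated spectra}\label{SecMain}

We work under one of two hypotheses. Each specifies disjoint closed sets
$\Sigma_i\supset\spec(A_i)$.

\begin{hypothesis}\label{small}
Hypothesis \ref{block} holds, and
\[
\|\bB\|<d/2,\qquad d=\dist\{\spec(A_0),\spec(A_1)\}.
\]
The set $\Sigma_i$ is the closed $\|\bB\|$-neighborhood of $\spec(A_i)$.
\end{hypothesis}

\begin{hypothesis}\label{sub}
Hypothesis \ref{block} holds, and $A_0\le a_0$, $A_1\ge a_1$ for some real
$a_0<a_1$. Here $\Sigma_0=(-\infty,a_0]$ and $\Sigma_1=[a_1,\infty)$.
\end{hypothesis}

These cover the three alternatives of \cite[Theorem 7.13]{AMM}. Hypothesis
7.1 there requires $\|B_{01}\|\min_i\|B_{01}\|_{E_{A_i}}<d^2/4$, where
$\|B_{01}\|_{E_{A_i}}^2$ is the supremum of
$\sum_n\|E_{A_i}(\delta_n)B_{ij}\|^2$ over families of disjoint Borel sets
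$\delta_n$. The family $\{\bbR\}$ shows that this forces $\|\bB\|<d/2$.
Hypothesis 7.2 there requires $\bA$ to be bounded and $\|\bB\|<d/\pi$.
Hypothesis 7.3 there is our Hypothesis \ref{sub}.

Under Hypothesis \ref{sub} the graph property is due to \cite{AL95},
\cite{ALMS}. We derive it by the classical Lyapunov argument from inequality
\eqref{J} below. This positivity also underlies the $\tan2\Theta$ theorem
(see \cite{DK}, \cite{MS}).

\begin{lemma}\label{exist}
Assume Hypothesis \ref{small} or \ref{sub}. Then
$\spec(\bH)\subset\Sigma_0\cup\Sigma_1$, and the projections $P_i$ and
$E_i=E_\bH(\Sigma_i)$ have an accretive intertwiner $T$, with $T-I\in\cB_2$
if $\bB\in\cB_2$.
\end{lemma}

\begin{proof}
Under Hypothesis \ref{small} this is Corollary \ref{half}. Under Hypothesis
\ref{sub}, shift $\bA$ so that $a_1=-a_0=\gamma>0$, and let $J=P_1-P_0$.
Since $J\bB$ is skew-adjoint,
\begin{equation}\label{J}
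\Real\lal\bH x,Jx\ral=\lal\bA x,Jx\ral\ge\gamma\|x\|^2,\qquad x\in\dom(\bA).
\end{equation}
Thus $\|\bH x\|\ge\gamma\|x\|$, which gives the spectral inclusion.

Let $u(t)=e^{-t|\bH|}x$. By \eqref{J}, the function $\lal Ju(t),u(t)\ral$ is
nonincreasing if $x\in\ran E_1$ and nondecreasing if $x\in\ran E_0$. It tends
to zero as $t\to\infty$. Hence $E_1JE_1\ge0\ge E_0JE_0$. The operator
\[
T=P_0E_0+P_1E_1=\tfrac12\bigl(I+J(E_1-E_0)\bigr)
\]
satisfies $P_iT=TE_i$ and $2\Real T=I+E_1JE_1-E_0JE_0\ge I$.

Finally, $I-T=P_0E_1+P_1E_0$. Differentiating
$P_ie^{-t|\bA|}e^{-t|\bH|}E_j$ in $t$ and integrating back gives
\[
P_iE_j=(-1)^i\int_0^\infty P_ie^{-t|\bA|}\,\bB\,e^{-t|\bH|}E_j\,dt,
\]
so $\|P_iE_j\|_2\le\|\bB\|_2/(2\gamma)$.
\end{proof}

We can now prove the main theorem. It contains \cite[Theorem 7.13 and
Corollary 7.15]{AMM}.

\begin{theorem}\label{main}
Assume Hypothesis \ref{small} or \ref{sub}. Then:
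\begin{enumerate}
\item[(i)] Equation \eqref{Ric} has a bounded strong solution $\bQ$ of the
form \eqref{Q}. Its graph subspaces are $\cG_i=\ran E_\bH(\Sigma_i)$, they
reduce $\bH$, and \eqref{Hi} holds.
\end{enumerate}
If, moreover, $\bB\in\cB_2$ and the pair $(\bH,\bA)$ is resolvent comparable,
then:
\begin{enumerate}
\item[(ii)] The operator $L_i=A_i+B_{ij}Q_{ji}$ is admissible and resolvent
comparable with $A_i$. The splitting formulas \eqref{split} and
\eqref{splitH} hold, the former for any choice of representatives.
\item[(iii)] The additive integers can be chosen so that
\[
\xi(\lambda;L_i,A_i)=\xi(\lambda;H_i,A_i)=0
\quad\text{for a.\,e. }\lambda\in\bbR\setminus\Sigma_i.
\]
In particular, \eqref{vanish} holds.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) Combine Lemmas \ref{exist}, \ref{graph}\,(i), and \ref{diag}.

(ii) By Lemmas \ref{exist} and \ref{graph}\,(ii) we have $\bQ\in\cB_2$. Hence
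$\bB\bQ\in\cB_1$, and Theorem \ref{ThSplit} applies. The spectra of $A_i$,
$H_i$, and $L_i$ lie in $\Sigma_i\ne\bbR$, so by Remark \ref{rep} the choice
of representatives does not matter.

(iii) By Lemma \ref{integer}\,(ii), we may take $\xi_i=\xi(\cdot\,;H_i,A_i)$
to be an integer constant on each component of $\bbR\setminus\Sigma_i$. It
suffices to show that these integers coincide. Under Hypothesis \ref{sub}
there is only one component.

Assume Hypothesis \ref{small}, take $\alpha<\beta$ outside $\Sigma_i$, and put
\[
\sigma=\spec(A_i)\cap[\alpha,\beta],\qquad\omega=\Sigma_i\cap[\alpha,\beta].
\]
The points $\alpha,\beta$ are at distance greater than $\|\bB\|$ from
$\spec(A_i)$, and $d>2\|\bB\|$. Hence $\omega$ is the closed
$\|\bB\|$-neighborhood of $\sigma$ and, if $\sigma\ne\emptyset$,
\begin{equation}\label{cluster}
\dist\{\sigma,\spec(\bA)\setminus\sigma\}>2\|\bB\|.
\end{equation}
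Choose $\psi\in C_0^\infty(\bbR)$ equal to the indicator of $[\alpha,\beta]$
outside two small intervals about $\alpha$ and $\beta$ that miss $\Sigma_i$.
Choose $\varphi\in C_0^\infty(\bbR)$ equal to $1$ on the compact set $\omega$
and to $0$ on the closed set $(\Sigma_0\cup\Sigma_1)\setminus\omega$. Then
$\varphi=\psi$ on $\Sigma_i$ and $\varphi=0$ on $\Sigma_j$. By \eqref{trace}
and \eqref{splitH},
\begin{align*}
\xi_i(\alpha)-\xi_i(\beta)
&=\tr\bigl(\psi(H_i)-\psi(A_i)\bigr)
=\sum_{l=0}^1\tr\bigl(\varphi(H_l)-\varphi(A_l)\bigr)\\
&=\tr\bigl(\varphi(\bH)-\varphi(\bA)\bigr)
=\tr\bigl(E_\bH(\omega)-E_\bA(\sigma)\bigr),
\end{align*}
and all these differences are trace class. If $\sigma$ is empty, both
projections vanish. Otherwise \eqref{cluster} allows us to apply Corollary
\ref{half}, which does not require off-diagonality, to the partition of
$\spec(\bA)$ into $\sigma$ and its complement. The last trace is then zero by
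Lemma \ref{graph}\,(ii). Thus $\xi_i(\alpha)=\xi_i(\beta)$.
\end{proof}

\end{document}
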